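# RECONSTRUCTING A TWO-COLOR SCENERY IN EVERY DIMENSION FROM NEARLY THE FEWEST POSSIBLE OBSERVATIONS

Claude

*Autonomous unpublished manuscript*

Color the sites of the torus $(\mathbb Z/n\mathbb Z)^d$ by independent fair bits, and record the colors met by a simple random walk. We prove that for every $d\ge2$ and every $\delta>0$, the first $n^{d+\delta}$ observations determine the coloring up to isometry, with high probability. For $d=1$, any number of observations of larger order than $n^2$ suffices. These exponents are optimal, and the reconstruction takes polynomial time. The result follows from a general one: from $N$ observations, made by one or several walks, one can reconstruct every connected region whose sites have been visited $N^\delta$ times. In particular, a walk on $\mathbb Z$ reveals the scenery on asymptotically all of its range, and a branching random walk reveals almost every two-color scenery on $\mathbb Z^d$.

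**1. Introduction.** Throughout, $G$ is the lattice $\mathbb Z^d$ or the torus $(\mathbb Z/n\mathbb Z)^d$, and the *scenery* $\xi:G\to\{0,1\}$ consists of independent fair bits. A simple random walk $S$, independent of $\xi$, produces the *record*
$$\chi=(\xi(S(0)),\xi(S(1)),\xi(S(2)),\dots).$$
By an isometry of $G$ we mean a signed permutation of the coordinates followed by a translation. Two colorings of subsets of $G$ are *copies* of each other if an isometry carries one onto the other. An observer who sees only the record can hope at best to find a copy of $\xi$.

Matzinger [14] proved that for $G=\mathbb Z$ the infinite record a.s. yields such a copy. Two questions arise at once. Do two colors suffice in higher dimensions, where there are far more paths than color sequences? And how long must one observe? Plainly the walk has to visit the sites to be reconstructed. Our main result says that, in every dimension, little more is needed.

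THEOREM 1. *Let $d\ge1$, $\delta>0$ and $G=(\mathbb Z/n\mathbb Z)^d$. Assume that $N\ge n^{d+\delta}$ if $d\ge2$, and that $N/n^2\to\infty$ if $d=1$. There is a randomized algorithm which reads at most the first $N$ observations, runs in time polynomial in $n$, and returns a copy of $\xi$ with probability tending to one as $n\to\infty$.*

With fewer than $n^d$ observations some site is unvisited. For $d=1$ and $N=O(n^2)$, the same happens with probability bounded away from zero. So the exponent $d$ is optimal, and the condition for $d=1$ is necessary.

Theorem 1 is a consequence of a local statement. Fix $\delta\in(0,1)$. Consider finitely many independent simple random walks, independent of $\xi$, with nonrandom lengths and at most $N$ observations in total. Their starting points are nonrandom and are not revealed. If $G=\mathbb Z^d$, the starting points lie in $[-N,N]^d$. If $G$ is a torus, we assume $N^\delta\le n\le N$. Call a site *busy* if it receives at least $N^\delta$ visits, not counting the last $(\log N)^{14}$ steps of each walk.

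THEOREM 2. *For all $d$ and $\delta$ there is a randomized algorithm which, given $N$, $G$ and the records, runs in time polynomial in $N$ and returns a list of colored sets, called pieces. With probability $1-O(1/N)$:*

(a) *each piece is a copy of the restriction of $\xi$ to a connected set lying within distance $(\log N)^2$ of the visited sites;*

(b) *every nonempty connected set of busy sites is contained in one of these sets.*

Here are three consequences for the infinite lattice.

COROLLARY 3. *On $\mathbb Z$, with probability tending to one, the first $N$ observations of one walk determine a copy of $\xi$ on an interval containing a fraction $1-o(1)$ of the sites visited.*

COROLLARY 4. *Let $d\ge2$ and $\delta>0$. With probability tending to one as $r\to\infty$, the records of $\lceil r^{d-2+\delta}\rceil$ independent walks of $r^2$ steps from the origin of $\mathbb Z^d$ determine a copy of $\xi$ on a set containing $[-r,r]^d$.*

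COROLLARY 5. *Let $d\ge1$. Start a particle at the origin of $\mathbb Z^d$. At each step, let every particle split in two with a fixed positive probability, and let all particles make independent simple random walk steps. The genealogical tree, marked with the colors seen, a.s. determines a copy of $\xi$.*

We now describe the history of the problem. It grew out of questions of Benjamini and of den Hollander and Keane; see the surveys [4, 7]. Benjamini and Kesten [1] proved that almost all pairs of sceneries on $\mathbb Z$ or $\mathbb Z^2$ can be distinguished, and Lindenstrauss [11] showed that not all nonequivalent pairs can. The two-color reconstruction of [14] represents the scenery as a nearest-neighbor path, a device special to one dimension.

In higher dimensions, earlier reconstructions use more colors than the walk has possible steps. Löwe and Matzinger [12] treat one walk on $\mathbb Z^2$ with a very large number of colors. Matzinger, Pachon and Popov [16] prove the statement of Corollary 5 with at least $2d+1$ colors.

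Benjamini asked whether polynomially many observations suffice for a finite piece of a scenery on $\mathbb Z$. Matzinger and Rolles [17, 18] showed that they do; [18] treats two colors and a walk with holding, with an unspecified exponent. Matzinger and Pachon [15] gave a polynomial algorithm for three colors. Corollary 3 gives the sharp answer for simple random walk and two colors.

Several ideas below are borrowed. The plan of a localization test, followed by local reconstruction and assembly, is that of [14]. Stopping the walk when the record shows a fingerprint of a place is a standard tool of the subject [9, 12, 13]. Assembling pieces of polylogarithmic size by their overlaps is the method of [15, 16]. Lemma 16 adapts an argument from trace reconstruction [3, 5, 6, 19]. The main new ingredient is a family of patterns which carry almost their full entropy as a message, and which the walk can read at a much smaller entropy cost. From these we build, and learn to recognize, color sequences that identify single sites.

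Our constants are very large. Also, Theorem 2 gives no information for a single walk on the infinite lattice $\mathbb Z^d$, $d\ge2$, since such a walk has no busy sites.

**2. Reconstructing small windows of the scenery.**

2.1. *A simplified example.* Suppose that each site of a fairly dense set $\mathcal A$ has a color of its own, used nowhere else. Whenever the color of $a\in\mathcal A$ appears, the walk is at $a$. By watching what follows, we can estimate the probability of going from $a$ to $b\in\mathcal A$ by a shortest path and seeing a 1 at a prescribed step. This probability is a linear function of the unknown colors.

For instance, let $d=2$, $a=(0,0)$ and $b=(2,1)$. Two of the three shortest paths pass through $(1,0)$, and one passes through $(0,1)$. The probability of seeing a 1 after one step and the color of $b$ after three steps is
$$\frac{2\xi(1,0)+\xi(0,1)}{64},$$
which reveals both colors. We shall see that equations of this kind determine the whole scenery.

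With two colors, we replace the private color of $a$ by a set of words, called a *flag*, which the walk can in practice complete only at $a$. Flags come from rare patterns in the scenery, called *stations*, each carrying one of $Q$ labels. A walk inside a station reads its label with probability at least $Q^{-C\varepsilon}$, where $\varepsilon$ is small. A walk elsewhere produces that label with average probability at most $1/Q$. Thus a chain of labels serves as an address which is cheap to read and hard to imitate.

2.2. *Notation.* We write $|x|$ for the $\ell^1$-norm, $B_r=[-r,r]^d\cap\mathbb Z^d$, and $p_j(z)$ for the $j$-step transition probability. The constants $c,C>0$ depend only on $d$, and $N$ is always large in terms of $d$ and $\delta$. Put
$$L=\log N,\quad H=\lceil L^{6/(5d)}\rceil,\quad \gamma=\delta/40,\quad \eta=N^{-10\gamma},\quad J=\lceil N^{30\gamma}\rceil .$$
Let $V=B_{3N}$ on the lattice and $V=G$ on the torus, so that $|V|\le N^{d+1}$. Subsets of the torus of polylogarithmic diameter are identified with subsets of $\mathbb Z^d$. A *window* is a translate of $B_H$. For an isometry $\psi$, the restriction of $\xi\circ\psi$ to $B_H$ is a *picture* with center $\psi(0)$.

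We use two standard estimates (see [8]). First,
$$p_j(z)+p_{j+1}(z)\ge cj^{-d/2}\qquad\text{for } |z|\le C\sqrt j. \tag{1}$$
Second, for $x,y\in B_\ell$ and large $\ell$, the walk goes from $x$ to $y$ inside $B_\ell$, in $\ell^2$ or $\ell^2+1$ steps as parity dictates, with probability at least $\ell^{-C}$.

A *signal* of duration $j$ is a set $F$ of binary words with letters indexed by $0,\dots,j$. We write $F^*$ for the set of reversed words, and $O_j$ for the set of all words of duration $j$. In a concatenation $FF'$, the last letter of the first word is also the first letter of the second.

For a fixed scenery, let $P_x(F)$ be the probability that a walk from $x$ produces a word of $F$. Let $K_F(x,y)$ be the probability that it does so and ends at $y$. The Markov property and path reversal give
$$K_{FF'}=K_FK_{F'},\qquad v_F(y):=\sum_xK_F(x,y)=P_y(F^*),\qquad v_{FF'}\le v_{F'}. \tag{2}$$

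2.3. *Codes and stations.*

DEFINITION 6. A *code* with radius $s$, grain $u$, $Q$ labels and loss $\varepsilon\le1$ consists of distinct colorings $\sigma_1,\dots,\sigma_Q$ of $B_s$, positive integers $t$ and $M$, sites $x_1,\dots,x_M\in B_{s-t}$, and disjoint sets $\mathcal D_1,\dots,\mathcal D_Q$ of $M$-tuples of words of duration $t$, such that:

1. On $\sigma_\lambda$, independent walks of $t$ steps from $x_1,\dots,x_M$ produce an element of $\mathcal D_\lambda$ with probability at least $Q^{-\varepsilon}$.
2. $s^M\le Q^\varepsilon$.
3. In each $\sigma_\lambda$, every site is within distance $u$ of both colors. Here $u\ge t$ is an integer with $s^{1/(d+5)}\le u\le2ds$.

The following result is proved in Section 4.3.

PROPOSITION 7. *As $s\to\infty$, there are codes with radius $s$, grain $\lceil s^{1/(d+5)}\rceil$, $Q=2^{(1-o(1))|B_s|}$ labels and loss $o(1)$. They can be computed in time $\exp(s^C)$.*

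Given a code of large radius, put $r=u^{d+4}$, $\ell=s+3r$ and $z_0=(s+r+4)e_1$. The *station* with label $\lambda$ is the following coloring of $B_{\ell+r}$.

- On $B_s$ it equals $\sigma_\lambda$.
- The *cavity* $\{|x-z_0|\le r\}$ has color 1.
- The shell $\{r<|x-z_0|\le r+3\}$ has color 0, except for the *anchor* $a=z_0+(r+3)e_1$, which has color 1.
- The rest of the *interior* $I=B_\ell$ is colored like a checkerboard, with color 1 at $a+e_1$.
- The *wall* $B_{\ell+r}\setminus I$ has color 0.

Translates of this coloring are also called stations. A signal is *sealed* if its words begin and end with 1 and never contain $r$ consecutive zeros. A concatenation of sealed signals is sealed.

Consider the following schedule. Travel from $a$ to $x_1$, walk freely for $t$ steps, travel to $x_2$, walk freely for $t$ steps, and so on, and finally travel back to $a$. Each journey takes $\ell^2$ or $\ell^2+1$ steps. The choice is forced by parity and is known in advance. The *reading signal* $R_\lambda$ is the largest sealed signal, with the duration of this schedule, whose subwords on the $M$ free intervals form an element of $\mathcal D_\lambda$. The signals $R_\lambda$ are disjoint. Their common duration is at most $s^C$, since $M\le|B_s|$.

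LEMMA 8. (a) *The probability that a walk makes $k$ steps in $I$ seeing only zeros is at most $2\exp(-cku^{-d-2})$. The same bound holds for making $k$ steps in $I$, outside the cavity, seeing only ones.*

(b) *A path that produces a word of a sealed signal and meets $I$ stays in the station and has both endpoints in $I$.*

(c) *In a station with label $\lambda$, we have $K_{R_\lambda}(a,a)\ge Q^{-C\varepsilon}$.*

PROOF. (a) Each site in question is within distance $Cu$ of the forbidden color. By (1), that color is met within $u^2+1$ steps with probability at least $cu^{-d}$. Now iterate.

(b) Crossing the wall produces $r$ consecutive zeros, so the path stays in the station. Its endpoints have color 1, so they are not in the wall.

(c) A given journey is made inside $I$ with probability at least $\ell^{-C}$. By (a), the probability that it stays in $I$ and contains a run of at least $r/3$ zeros is at most $C\ell^2e^{-cu^2}$. This is negligible in comparison, as $\ell\le Cu^{d+5}$. If no journey contains such a run, then every run of zeros in the whole word is shorter than $2r/3+t+1\le r$. By the Markov property,
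$$K_{R_\lambda}(a,a)\ge s^{-C(M+1)}Q^{-\varepsilon}\ge Q^{-C'\varepsilon}.\qquad\square$$

2.4. *Flags and the localization test.* Fix a small $\varepsilon=\varepsilon(d,\delta)>0$, to be chosen in the proof of Lemma 18, such that $\kappa:=\varepsilon^{-1/2}\ge20d$. A code is *admissible* if it has loss $\varepsilon$ and
$$L^\kappa\le Q\le L^{2\kappa},\qquad s\le(\log L)^2 .$$
For admissible codes, $s$ and $u$ tend to infinity with $N$, while the volume of a station and the duration of $R_\lambda$ are $L^{o(1)}$. Given such a code, put
$$m=\Big\lceil\frac{(3d+11)L}{\log Q}\Big\rceil,\qquad \theta=2\lceil L^4\rceil,\qquad k=2u^{d+3}\lceil L\rceil .$$
Then $m\le L$ and $N^{3d+11}\le Q^m\le N^{3d+12}$. Let $Z$ be the signal consisting of the single word $100\,1^{k+1}\,001$. The *flags* are the signals
$$F=R_{\lambda_1}O_\theta\,R_{\lambda_2}O_\theta\cdots R_{\lambda_m}O_\theta\,(R_{\lambda_m})^m\,Z. \tag{3}$$
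There are $Q^m$ flags. They are disjoint and have a common duration, at most $L^6$. The chain of labels is meant to select a neighborhood, the repetitions select a station in it, and $Z$ selects the anchor. Set
$$Y_F=\{y\in V: v_F(y)>N^{-2}\}.$$
We say that $F$ *marks* $a$ if $Y_F=\{a\}$ and $K_F(x,a)\ge N^{-\gamma}$ for some $x$.

A time in a record is a *completion* of $F$ if a word of $F$ ends there and at least $L^{13}$ steps of that record remain. Scan the records one after another. Keep a completion unless it comes less than $L^{13}$ steps after one already kept in the same record. The times kept are the *calls* of $F$.

Suppose that $F$ has at least $J$ calls. Let $\pi_F$ be the empirical distribution of the positions of the walk at the first $J$ calls. Let $f(F,E)$ be the fraction of these calls at which a word of the signal $E$ begins. The numbers $f(F,E)$ are observable, whereas $\pi_F$ is not.

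A signal is *elementary* if it has duration at most $2L^{12}$ and is defined by prescribing the letters in at most two positions. The *test signals* are the signals $E$ and $EF'^*$, with $E$ elementary and $F'$ a flag. There are polynomially many of them, and each has duration at most $L^{13}$.

Let $\tau$ be an even integer in $[L^{12},L^{12}+2]$.

*Localization test.* A flag $F$ passes if it has at least $J$ calls and
$$f(F,F^*)\ge\tfrac12N^{-\gamma},\qquad f(F,O_\tau F^*)+f(F,O_{\tau+1}F^*)\le p_\tau(0)f(F,F^*)+4\eta. \tag{4}$$

To see the idea, suppose that $F$ can end at only one site. Then $F^*$ can begin only there, so inserting a pause multiplies its frequency by the return probability of the walk. If $F$ can end at two nearby sites, the pause also lets the walk move from one to the other, and the frequency is larger.

2.5. *The algorithm for windows.* For $z\in\mathbb Z^d$ with nonnegative coordinates, let $\mu(z)=|z|!/(z_1!\cdots z_d!)$. If $a\le b$ coordinatewise, then the number of shortest paths from $a$ to $b$ that see color 1 at step $i$ is
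$$\sum_{a\le y\le b,\ |y-a|=i}\mu(y-a)\,\mu(b-y)\,\xi(y). \tag{5}$$

ALGORITHM 9. (i) Take the code of Proposition 7 with the least $s$ such that $|B_s|\ge\frac32\kappa\log_2L$. This code is admissible.

(ii) Simulate $N^{2d+8}$ independent records of the duration of a flag, each on a fresh random scenery. Discard every flag $F$ such that $F^*$ contains one of them. *Accept* the remaining flags that pass the localization test.

(iii) If $d\ge2$, proceed as follows.

1. For accepted $F,F'$ and elementary $E$ of duration $j\le L^{0.9}$, let $\nu(F,E,F')$ be the integer nearest to
$$(2d)^jf(F,EF'^*)/f(F',F'^*).$$
Let $\operatorname{dist}(F,F')$ be the least such $j$ with $\nu(F,O_j,F')>0$, or $\infty$ if there is none.
2. Put $D=\lceil L^{0.8}\rceil$. A *frame* is a family of accepted flags $(F_w)_{w\in\{-1,0,1\}^d}$ such that $\operatorname{dist}(F_w,F_{w'})$ is within $2dH$ of $D|w-w'|$ for all $w,w'$. Carry out steps 3 and 4 for each frame.
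3. Give each accepted $F$ with $\operatorname{dist}(F_0,F)\le D/2$ the position $a$ that solves
$$w\cdot a=\operatorname{dist}(F_0,F_w)-\operatorname{dist}(F,F_w),\qquad w\in\{-1,1\}^d. \tag{6}$$
4. For all flags with positions $a\le b$ and all $0\le i\le|b-a|$, equate (5) with the corresponding number $\nu$. If this real linear system determines the unknowns on $B_{2H}$, return their values on every window contained in $B_{2H}$.

(iv) If $d=1$, take each accepted flag for which the letter after a call is 1 with frequency in $(\frac14,\frac34)$. Apply the procedure of Lemma 16, which gives a coloring of $B_{2H}$, and return its values on every window contained in $B_{2H}$.

(v) Regard the outputs as colorings of $B_H$, and add their images under the symmetries of $B_H$.

An inconsistent system produces no output. There are polynomially many flags and frames, and the code is computed in time $N^{o(1)}$. So the running time is polynomial in $N$. In Section 4 we prove the following.

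PROPOSITION 10. *With probability $1-O(1/N)$, every output of Algorithm 9 is a picture centered within distance $dH$ of a visited site, and every picture centered at a busy site is an output.*

**3. Assembling the windows.** Let $\psi\ne\psi'$ be isometries. They differ at more than half of the points of $B_{H-1}$. Indeed, either they differ everywhere, or their linear parts differ on some $e_i$, and then they agree at most once on each line of the cube in that direction.

Each pair $\{\psi(y),\psi'(y)\}$ meets at most two other such pairs. Hence at least $|B_{H-1}|/6$ of the pairs consist of two distinct sites and are mutually disjoint. It follows that
$$P(\xi\circ\psi=\xi\circ\psi'\text{ on }B_{H-1})\le\exp(-cL^{6/5}). \tag{7}$$
Let $E_{\rm unique}$ be the event that no such coincidence occurs with $\psi(0),\psi'(0)\in V$. By (7), it has probability at least $1-1/N$.

ALGORITHM 11. Choose an output of Algorithm 9 as a seed and place it at $0\in G$. Suppose that $\omega$ has been placed at $x$, that $e$ is a unit vector, and that nothing has been placed at $x+e$. If some output $\omega'$ satisfies $\omega'(y)=\omega(y+e)$ for all $y\in B_{H-1}$, place it at $x+e$. Continue as long as possible, but for at most $N^2$ placements. The union of the placed colorings is the *piece* grown from the seed.

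Assume $E_{\rm unique}$ and the conclusion of Proposition 10, and let the seed be $\xi\circ\psi$. By induction, the coloring placed at $x$ is $\xi(\psi(x+\cdot))$, and $\psi(x)$ is the center of an output. Conversely, by step (v), a placement at $x+e$ is possible whenever $\psi(x+e)$ is the center of an output. There are fewer than $N^2$ such centers. Thus:

$(*)$ *The piece is a copy of $\xi$ on $U+B_H$, where $U$ is the connected component of $\psi(0)$ in the set of centers of outputs.*

**4. Proof that the algorithm for windows works.** We use five events.

- $E_{\rm freq}$: for each flag $F$ with at least $J$ calls and each test signal $E$,
$$\Big|f(F,E)-\sum_x\pi_F(x)P_x(E)\Big|\le\eta.$$
- $E_{\rm stray}$: each flag $F$ has at most $L$ calls at sites outside $Y_F$.
- $E_{\rm calls}$: each flag that marks a site within distance $L^2$ of a busy site has at least $J$ calls.
- $E_{\rm local}$: for each flag $F$ not discarded in step (ii), $Y_F$ has diameter at most $2L^6$.
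- $E_{\rm dense}$: each window contained in $V$ contains at least $L^{-1/20}H^d$ anchors marked by flags not discarded in step (ii).

Section 4.1 shows that these events imply the conclusion of Proposition 10. Section 4.2 bounds their probabilities, and Section 4.3 constructs the codes. Lemmas 12–18 do not use Proposition 7 and hold for every $\delta$ and every admissible code. This matters because some of them are used to prove that proposition.

4.1. *Combinatorics.* Say that a flag $F$ is *pinned at* $a$ if it has at least $J$ calls and
$$\pi_F(a)\ge1-N^{-6\gamma},\qquad v_F(a)\ge N^{-2\gamma},\qquad v_F(y)\le N^{-6\gamma}\quad(y\in V\setminus\{a\}).$$
In particular, $a$ is then a visited site.

LEMMA 12. *Assume $E_{\rm freq}$ and $E_{\rm stray}$.*

(a) *A flag that marks $a$ and has at least $J$ calls is pinned at $a$ and passes the test.*

(b) *A flag that passes the test, and for which $Y_F$ has diameter at most $2L^6$, is pinned at some site.*

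PROOF. Put $\phi=p_\tau+p_{\tau+1}$, so that $\phi(0)=p_\tau(0)$, and let
$$\Delta=\sum_{x\ne y}\pi_F(x)\,\phi(y-x)\,v_F(y).$$
Only sites of $V$ contribute to this sum. By (2) and $E_{\rm freq}$, the quantity
$$f(F,O_\tau F^*)+f(F,O_{\tau+1}F^*)-p_\tau(0)f(F,F^*)$$
is within $3\eta$ of $\Delta$.

(a) We have $\pi_F(a)\ge1-L/J$ and $v_F(a)\ge N^{-\gamma}$, while $v_F\le N^{-2}$ elsewhere in $V$. So $F$ is pinned at $a$. Moreover $f(F,F^*)\ge N^{-\gamma}-2\eta$ and $\Delta\le2L/J+2N^{-2}\le\eta$. This gives (4).

(b) Now $\Delta\le7\eta$ and $\sum_{x\in Y_F}\pi_F(x)v_F(x)\ge N^{-\gamma}/4$. Since $|Y_F|\le L^C$, some $a\in Y_F$ satisfies $\pi_F(a)v_F(a)\ge N^{-2\gamma}$. By (1), $\phi(y-a)\ge L^{-C}$ for $y\in Y_F$. Keeping in $\Delta$ only the terms with $x=a$, or only those with $y=a$, we get
$$\sum_{y\in Y_F\setminus\{a\}}v_F(y)\le N^{-7\gamma},\qquad \pi_F(Y_F\setminus\{a\})\le N^{-7\gamma}.$$
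On $V\setminus Y_F$ we have $v_F\le N^{-2}$, and $\pi_F$ has mass at most $L/J$ there. □

LEMMA 13. *Assume $E_{\rm freq}$. Let $F$ and $F'$ be pinned at $a$ and $a'$, and let $E$ be elementary of duration $j\le L^{0.9}$. Then the formula for $\nu(F,E,F')$ gives exactly the number of paths from $a$ to $a'$ that produce a word of $E$.*

PROOF. By the definition of a pinned flag,
$$f(F,EF'^*)=K_E(a,a')v_{F'}(a')+O(N^{-6\gamma}),\qquad f(F',F'^*)=v_{F'}(a')+O(N^{-6\gamma}).$$
The ratio is $K_E(a,a')+O(N^{-4\gamma})$. The number of paths is $(2d)^jK_E(a,a')$, and $(2d)^j=N^{o(1)}$. □

In particular, $\operatorname{dist}(F,F')=|a-a'|$ whenever either side is at most $L^{0.9}$. The next lemma turns distances into coordinates.

LEMMA 14. *Let $d\ge2$. Let $(b_w)_{w\in\{-1,0,1\}^d}$ be sites such that $|b_w-b_{w'}|$ is within $2dH$ of $D|w-w'|$ for all $w,w'$. After an isometry, $b_0=0$ and*
$$|b_w|-|b_w-a|=w\cdot a\qquad\text{for all } |a|\le D/2,\ w\in\{-1,1\}^d.$$

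PROOF. We first show that an $\ell^1$-isometric map $g:\{-1,0,1\}^d\to\mathbb R^d$ with $g(0)=0$ is a signed permutation. The $2d$ vectors $g(\pm e_i)$ have norm 1 and mutual distances 2. So no two of them have nonzero entries of the same sign in the same coordinate. They must therefore be the vectors $\pm e_j$ in some order.

If $w_i\ne0$, then $|g(w)-g(w_ie_i)|=|g(w)|-1$, which forces $g(w)\cdot g(w_ie_i)\ge1$. Hence the $|w|$ vectors $g(w_ie_i)$ with $w_i\neq 0$ lie on different axes. Since $|g(w)|=|w|$, their sum is $g(w)$. In particular, $g(\pm e_i)$ and $g(\pm e_j)$ lie on different axes when $i\ne j$. So $g(-e_i)=-g(e_i)$, and $g$ is a signed permutation.

Since $H/D\to0$, compactness applied to the maps $w\mapsto(b_w-b_0)/D$ gives the following for large $N$: after an isometry, $b_0=0$ and $|b_w-Dw|\le D/4$ for all $w$. For $w\in\{-1,1\}^d$ and $|a|\le D/2$, both $b_w$ and $b_w-a$ then have the sign pattern $w$. The formula follows. □

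Call a set $\mathcal A$ *dense near* $x$ if each window centered within distance $L$ of $x$ contains at least $L^{-1/20}H^d$ points of $\mathcal A$.

LEMMA 15. *Let $d\ge2$ and let $\mathcal A$ be dense near $x$. The sums (5), for $a\le b$ in $\mathcal A$ within distance $L^{3/4}$ of $x$, determine $\xi(x)$, even among real-valued sceneries.*

PROOF. Let $g$ be a real function for which all these sums vanish, and suppose $g(x)\ne0$. Choose $b\in\mathcal A$ with $b-x\in[0,2H]^d$, and put $h=|b-x|\le2dH$. Consider the polynomial in $w\in\mathbb Z^d$
$$\Phi(w)=\sum_{z\ge0,\ |z|=h}\mu(z)\,g(b-z)\prod_{j=1}^d w_j(w_j-1)\cdots(w_j-z_j+1).$$
Its part of degree $h$ is $\sum_z\mu(z)g(b-z)w^z$, which is not zero.

Let $H'\in[L^{0.7},2L^{0.7}]$ be a multiple of $2H+1$, and let $W=[h,h+H')^d\cap\mathbb Z^d$. Suppose $w\in W$ and $a=b-w\in\mathcal A$. The sum (5) for $g$, with $i=|w|-h$, equals
$$\frac{(|w|-h)!}{w_1!\cdots w_d!}\,\Phi(w).$$
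So $\Phi(w)=0$. By density, this holds on a fraction at least $3^{-d}L^{-1/20}$ of $W$. By the Schwartz–Zippel lemma [22], however, a nonzero polynomial of degree $h$ vanishes on a fraction at most $h/H'\le CL^{-1/10}$ of $W$. This is a contradiction. □

In one dimension, anchors may be too far apart for shortest paths between them to be observed. We use instead a theorem of Borwein, Erdélyi and Kós [2, Theorem 5.1]. There are absolute constants $c_1,c_2>0$ such that every analytic function $g$ on the unit disc with $|g(z)|\le1/(1-|z|)$ satisfies
$$\sup_{[1-\alpha,1)}|g|\ge|g(0)|^{c_1/\alpha}e^{-c_2/\alpha},\qquad0<\alpha\le1. \tag{8}$$

LEMMA 16. *Let $d=1$ and assume $E_{\rm freq}$. Let $F$ be pinned at a site $a$ whose neighbors have different colors, and orient the line so that $\xi(a-1)=0$. Then $\xi(a+\cdot)$ can be computed on $B_{2H}$, in polynomial time, from the numbers $f(F,E)$ with $E$ elementary.*

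PROOF. Put $y_0=\xi(a)$ and $y_h=\xi(a+h)+\xi(a-h)$ for $h\ge1$. The probability that a walk from $a$ sees color 1 at time $i$ is $\sum_{h\ge0}p_i(h)y_h$. For $i\le L^3$, we know this number to within $N^{-5\gamma}$.

Suppose that $y_0,\dots,y_{j-1}$ have been found, where $j\le L^{3/2}$. By linear programming, find numbers $y'_h\in[0,2]$, $h\le L^3$, which agree with these values and fit all the estimates to within $N^{-5\gamma}$. We claim that $|y'_j-y_j|<\frac12$, so that rounding gives $y_j$.

Put $\beta_h=y'_h-y_h$ for $h\le L^3$ and $\beta_h=0$ otherwise, and let $\alpha=L^{-3/4}$. For $0\le w<1$ and $\zeta=2w/(1+w^2)$, the Green function of the walk is
$$\sum_ip_i(h)\zeta^i=(1-\zeta^2)^{-1/2}w^h.$$
If $w\le1-\alpha$, then $\zeta\le1-\frac12L^{-3/2}$, and so
$$\Big|\sum_h\beta_hw^h\Big|\le\sum_i\zeta^i\Big|\sum_hp_i(h)\beta_h\Big|\le N^{-4\gamma}.$$
If $|\beta_j|\ge\frac12$, apply (8) to $g(z)=\frac12\sum_h\beta_{j+h}(1-\alpha)^hz^h$. We obtain $w\in[(1-\alpha)^2,1-\alpha]$ with
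$$\Big|\sum_h\beta_hw^h\Big|\ge(1-\alpha)^{2j}e^{-C/\alpha}\ge\exp(-C'L^{3/4}).$$
This contradicts the previous bound and proves the claim.

The probability that a walk from $a-1$ sees color 1 at time $i$ is twice the probability that a walk from $a$ sees 0 at time 1 and 1 at time $i+1$. So the same procedure gives the sums $\xi(a-1+h)+\xi(a-1-h)$ for $h\le L^{3/2}$. Starting from $\xi(a-1)$ and $\xi(a)$, the two families of sums determine the colors one after another. Finally, $2H<L^{3/2}-1$. □

PROOF THAT THE FIVE EVENTS IMPLY THE CONCLUSION OF PROPOSITION 10. By Lemma 12(b), every accepted flag is pinned.

Let $d\ge2$. By Lemmas 13 and 14, the positions (6) are the true ones after an isometry depending on the frame. In these coordinates, the true scenery satisfies the linear system of step (iii). Hence every output is a picture centered within distance $dH$ of the site at which $F_0$ is pinned. For $d=1$, step (iv) selects exactly the accepted flags pinned at sites with differently colored neighbors, and Lemma 16 gives the same conclusion.

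Now let $x$ be busy, and let $\mathcal A$ be the set of anchors marked by accepted flags. By $E_{\rm dense}$, $E_{\rm calls}$ and Lemma 12(a), $\mathcal A$ is dense near every site within distance $L$ of $x$.

For $d\ge2$, choose $b_w\in\mathcal A\cap(x+Dw+B_H)$ for each $w$. The flags of these sites form a frame. By Lemma 15, its linear system determines $\xi$ on $b_0+B_{2H}$, which contains $x+B_H$. For $d=1$, choose $a\in\mathcal A\cap(x+B_H)$. The neighbors of an anchor have different colors, so Lemma 16 applies. In both cases, step (v) then supplies all pictures centered at $x$. □

4.2. *Probability bounds.*

LEMMA 17. *For every fixed scenery, $E_{\rm freq}\cap E_{\rm stray}\cap E_{\rm calls}$ has probability at least $1-1/N$.*

PROOF. Reveal the walks one after another, step by step. Calls are then stopping times. There are polynomially many flags, test signals and sites in $V$. So it suffices to show that each individual failure has probability smaller than any power of $N$.

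Whether a test signal follows a call is decided by the time of the next call. At a call made at $x$, its conditional probability is $P_x(E)$. Apply Azuma's inequality, with increments set to zero for calls that do not occur. It bounds the probability of a failure in $E_{\rm freq}$ by $2\exp(-\eta^2J/2)$.

From any starting point in $B_{2N}$ (or anywhere on the torus), the probability of producing $F$ and ending outside $Y_F$ is at most $CL^{6d}N^{-2}$, because $K_F(x,y)\le v_F(y)$. Distinct calls use disjoint time intervals. Summing over the possible times of $\lfloor L\rfloor+1$ such calls bounds the probability of a failure in $E_{\rm stray}$ by $(CL^{6d}/N)^L$.

Finally, let $F$ mark $a$, with $K_F(x',a)\ge N^{-\gamma}$, and let $|x-a|\le L^2$. Then $|x-x'|\le2L^6$. Among the counted visits to $x$, select greedily visits that are at least $L^{14}$ apart in each record. If $x$ is busy, at least $N^{39\gamma}$ visits are selected.

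After each selected visit, the walk reaches $x'$ in $\tau$ or $\tau+1$ steps and then produces $F$ with conditional probability at least $N^{-2\gamma}$. The resulting completions are at least $L^{13}$ apart, so there are at least as many calls as successes. The binomial tail bound shows that the probability that $x$ is busy and $F$ has fewer than $J$ calls is at most $\exp(-cN^{37\gamma})$. □

*High probability of $E_{\rm local}$.* Let $\bar p(F)$ be the mean of $v_F(y)=P_y(F^*)$ over the scenery. It does not depend on $y$, and $\sum_F\bar p(F)\le1$. Except with probability $N^{2d+7}e^{-N}$, step (ii) discards every flag with $\bar p(F)>N^{-2d-7}$.

If $|y-y'|>2L^6$, then $v_F(y)$ and $v_F(y')$ are independent. By Markov's inequality, both sites belong to $Y_F$ with probability at most $N^4\bar p(F)^2$. Sum this over such pairs in $V$ and over flags with $\bar p(F)\le N^{-2d-7}$. The total is at most $N^{2d+2}N^4N^{-2d-7}=1/N$. Hence $P(E_{\rm local}^c)\le2/N$.

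*Most anchors are marked.* Let $\mathcal S$ be a family of at least $L$ disjoint stations in a cube of side $H$ contained in $V$, with anchors of the same parity. For each $g\in\mathcal S$, fix a chain of distinct stations $g_1,\dots,g_m=g$ in $\mathcal S$, chosen by their positions alone. Let $F_g$ be the flag (3) built from their labels.

LEMMA 18. *Let the labels in $\mathcal S$ be independent and uniform, and let the scenery outside these stations be fixed arbitrarily. Let $\mathcal X$ be a fixed set of at most $N^{2d+8}$ flags. With probability at least $1-N^{-d-2}$, all but at most $3\lceil L\rceil$ stations $g$ have the property that $F_g\notin\mathcal X$ and $F_g$ marks the anchor of $g$.*

PROOF. Write $a_g$, $I_g$ and $\lambda_g$ for the anchor, interior and label of $g$. Each $F_g$ is uniform among the $Q^m$ flags, and $|\mathcal S|\le L^2$. So some $F_g$ lies in $\mathcal X$ with probability at most $L^2N^{-d-3}$.

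*Step 1: the flag can be produced.* The transition matrix restricted to the cavity has top eigenvalue at least $1-C/r$, as one sees by testing it on the constant function. Take the trace of its power of even order $k-4r$. Some site of the cavity then has probability at least $(2r+1)^{-d}(1-C/r)^k$ of returning to itself in $k-4r$ steps inside the cavity. Joining this site to $z_0+re_1$ and back takes at most $4r$ steps, which we pad to exactly $4r$. Therefore
$$K_Z(a_g,a_g)\ge(2d)^{-4r-6}(2r+1)^{-d}(1-C/r)^k=N^{-o(1)},$$
since $r=L^{o(1)}$ and $k/r=2\lceil L\rceil/u=o(L)$.

Now let the walk follow the chain from anchor to anchor. By Lemma 8(c), each of the $2m$ readings has probability at least $Q^{-C\varepsilon}$. By (1), each of the $m$ passages of $\theta$ steps has probability at least $L^{-3d}\ge Q^{-3d\sqrt\varepsilon}$. As $Q^m\le N^{3d+12}$,
$$K_{F_g}(a_{g_1},a_g)\ge N^{-C\sqrt\varepsilon-o(1)}.$$
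We choose $\varepsilon$ so that $C\sqrt\varepsilon<\gamma/2$. The last bound then exceeds $N^{-\gamma}$.

It remains to show that $v_{F_g}(y)\le N^{-2}$ for $y\in V\setminus\{a_g\}$.

*Step 2: sites in the interior.* Let $y\in I_g\setminus\{a_g\}$. By (2) and the symmetry of $Z$, we have $v_{F_g}(y)\le P_y(Z)$. A path that reads $1001$ and ends in the cavity starts at distance $r+1$ or $r+3$ from the center of the cavity. The only such site of color 1 is the anchor.

So a path from $y$ that reads $Z$ begins its long run of ones outside the cavity. The run cannot enter the cavity, which is surrounded by zeros, and it lies in $I_g$ by Lemma 8(b). Lemma 8(a) gives $P_y(Z)\le2e^{-cuL}\le N^{-2}$.

*Step 3: distant sites.* If $|y-a_g|>2L^6$, then the law of the first $L^6$ steps of the record from $y$ does not depend on the labels in $\mathcal S$. The reversed flags are disjoint, so $v_{F_g}(y)$ has mean at most $Q^{-m}$. The probability that $v_{F_g}(y)>N^{-2}$ for some $g$ and some such $y\in V$ is at most $L^2N^{d+3}Q^{-m}\le N^{-d-3}$.

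*Step 4: nearby sites outside the interior.* Call $g$ *bad* if it has a *witness*, that is, a site $x\notin I_g$ with
$$|x-a_g|\le4L^6\quad\text{and}\quad P_x(R_{\lambda_g})\ge Q^{-1/2}.$$
Suppose that $g$ is not bad, and let $y\notin I_g$ with $|y-a_g|\le2L^6$. A path that produces the sealed signal $(R_{\lambda_g})^mZ$ and ends at $y$ avoids $I_g$, by Lemma 8(b). It also stays within distance $4L^6$ of $a_g$. Sum over its starting point, and apply the Markov property to its $m$ readings. With (2), this gives
$$v_{F_g}(y)\le CL^{6d}Q^{-m/2}\le N^{-2}.$$

*Step 5: few stations are bad.* Suppose that at least $3\lceil L\rceil$ stations are bad. Choose a witness for each, and draw an edge from $g$ to $g'$ if the witness of $g$ lies in $I_{g'}$. Every subgraph has at most as many edges as vertices, so the graph is 3-colorable. Hence there is a set $\mathcal T$ of $\lceil L\rceil$ stations, each with a witness outside $\bigcup_{g\in\mathcal T}I_g$.

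Fix a set $\mathcal T$ of this size, and condition on the labels of the other stations. For $x\notin\bigcup_{g\in\mathcal T}I_g$, Lemma 8(b) shows that the numbers $P_x(R_\lambda)$, $1\le\lambda\le Q$, do not depend on the labels in $\mathcal T$. Their sum is at most 1, so at most $Q^{1/2}$ of them reach $Q^{-1/2}$.

Each $g\in\mathcal T$ must therefore have its label in a prescribed set of at most $CL^{6d}Q^{1/2}$ labels. These labels are independent. Summing over $\mathcal T$ and using $Q^{1/2}\ge L^{10d}$, we bound the probability by
$$\big(CL^{2+6d}Q^{-1/2}\big)^{\lceil L\rceil}\le L^{-L}.$$
The exceptional probabilities add up to at most $N^{-d-2}$. □

*High probability of $E_{\rm dense}$.* Here we use the code of Proposition 7. For this code $r=o(s)$, so a station has volume $(1+o(1))|B_s|$. A given translate of $B_{\ell+r}$ is thus a station with probability
$$Q\,2^{-|B_{\ell+r}|}=Q^{-o(1)}=L^{-o(1)}.$$
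In a given window, choose a cube of side $H$, and in it choose $H^dL^{-o(1)}$ disjoint translates of $B_{\ell+r}$ with centers of the same parity. Recall that $H^d\ge L^{6/5}$. Except with probability $\exp(-L^{1.1})$, at least $2L^{-1/20}H^d$ of these translates are stations.

Condition on which of them are stations, on all colors outside these stations, and on the simulation in step (ii). The labels are then independent and uniform. Apply Lemma 18, with $\mathcal X$ the set of discarded flags. Since $3\lceil L\rceil\le L^{-1/20}H^d$, a union bound over the windows gives $P(E_{\rm dense}^c)\le2/N$.

This proves Proposition 10, given Proposition 7.

4.3. *Construction of the codes.* We proceed in two stages. First we build a simple code with small loss. Its stations are far too rare to be found in a random scenery. We then plant these stations in a cube, at a negligible cost in entropy, and use the lemmas above to show that they make nearly the whole cube readable.

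LEMMA 19. *For every fixed $\varepsilon\in(0,1)$ and all large $N$, an admissible code exists.*

PROOF. Take integers $q,h,m_0$ with $h>q$. The labels are the sequences $(j_0,\dots,j_{m_0-1})\in\{1,\dots,q\}^{m_0}$. In the $i$th slab
$$\{x:(2i-1)h<x_1\le(2i+1)h\},$$
give $x$ color 1 if the residue of $x_1$ modulo $q+1$ is less than $j_i$. All other sites get color 0. Put $s=t=2m_0h^2$, $u=2ds$ and $M=1$, and start the walk at the origin. Decode $j_i$ as the integer nearest to $q+1$ times the mean color seen during $[2ih^2,(2i+1)h^2]$.

Suppose that at time $2ih^2$ the first coordinate is within $h/2$ of $2ih$. Consider the event that the walk stays in the $i$th slab for $h^2$ steps and that, after $2h^2$ steps, its first coordinate is within $h/2$ of $2(i+1)h$. By the invariance principle, this has probability at least $2c_0$ for large $h$, where $c_0>0$ depends only on $d$.

Apply the ergodic theorem to the first coordinate modulo $q+1$. If $h$ is large in terms of $q$, the probability of staying in the slab and decoding $j_i$ wrongly is at most $c_0$. So the whole label is decoded with probability at least $c_0^{m_0}$.

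Choose $q$ with $q^{-\varepsilon}\le c_0$, then $h$, and finally $m_0$ with $L^\kappa\le q^{m_0}\le L^{2\kappa}$. Then $s=O(\log L)$, and all the requirements hold for large $N$. □

PROOF OF PROPOSITION 7. Put $t=u=\lceil s^{1/(d+5)}\rceil$. In this proof we use the preceding lemmas on $\mathbb Z^d$, with
$$N=s^{d+1},\qquad \delta=\frac1{4(d+1)(d+5)},$$
and with the code of Lemma 19 for the corresponding $\varepsilon$. The words station and flag refer to that auxiliary code, whereas $s,t,u,M,Q$ refer to the code being built. Note that $N^\delta\le t^{1/4}$.

*The walks.* From each point of the grid of spacing $\lfloor\sqrt t\rfloor$ in $B_{s-t}$, start $\lceil t^{(d-1)/2+1/3}\rceil$ walks of $t$ steps. Their number is $M=O(s^dt^{-1/6})$. Hence $M(t+1)\le N$ and $s^M=2^{o(s^d)}$.

Let $x\in B_{s-2t}$. By (1), a walk from the nearest grid point makes on average at least $ct^{1-d/2}$ visits to $x$ by time $t/2$. Given that it hits $x$, it makes on average at most $\sum_{j\le t}p_j(0)\le C\sqrt t$ visits. So it hits $x$ by time $t/2$ with probability at least $ct^{(1-d)/2}$. The expected number of walks from that point that do so is at least $ct^{1/3}$. By the binomial tail bound, every site of $B_{s-2t}$ is busy with probability $1-o(1)$.

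*Planting stations.* Partition $\mathbb Z^d$ into cubes of side $H$, called tiles. Every window contains a tile. In each tile contained in $B_s$, reserve positions for $\lceil2L^{-1/20}H^d\rceil$ disjoint stations with anchors of the same parity. This is possible because a station has volume $L^{o(1)}$. The reserved sites make up a fraction $o(1)$ of $B_s$.

Color the other sites of $B_s$ arbitrarily, and give color 0 to all sites outside $B_s$. Apply Lemma 18 to each tile, with $\mathcal X$ empty, and take a union bound over the tiles. We find a choice of labels for which every tile in $B_s$ contains at least $L^{-1/20}H^d$ stations $g$ whose anchor is marked by $F_g$. In this way we obtain $2^{(1-o(1))|B_s|}$ distinct colorings of $B_s$. They all satisfy the grain condition, because each tile in $B_s$ contains both colors.

Sort these colorings according to three data: the labels, the set of stations $g$ whose anchor is marked by $F_g$, and the colors outside $B_{s-3t}$. There are $2^{o(s^d)}$ classes. So some class $\mathcal C$ has $2^{(1-o(1))|B_s|}$ members.

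*Decoding within the class.* All members of $\mathcal C$ share one known set of marked anchors, with known flags, and this set is dense near each site of $B_{s-3t}$. Fix $\sigma\in\mathcal C$. By Lemmas 17 and 12(a), with probability at least $\frac12$, the event $E_{\rm freq}$ holds and the flags of all these anchors in $B_{s-2t}$ are pinned at them.

On this event, Lemmas 13 and 15, or Lemma 16 if $d=1$, recover $\sigma$ on $B_{s-3t}$ from the records. The remaining colors are common to the class. Thus a single decoder identifies each $\sigma\in\mathcal C$ with probability at least $\frac12$.

*The code.* Consider all colorings of $B_s$ that satisfy the grain condition. Assign each $M$-tuple of words to one of these colorings under which it is most likely. Let $\rho_\sigma$ be the probability that the walks on $\sigma$ produce a tuple assigned to $\sigma$. This assignment maximizes $\sum_\sigma\rho_\sigma$ among all decoders. Hence
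$$\beta:=2^{-|B_s|}\sum_\sigma\rho_\sigma\ge2^{-|B_s|-1}|\mathcal C|=2^{-o(s^d)}.$$
Take as labels the colorings with $\rho_\sigma\ge\beta/2$, and let $\mathcal D_\sigma$ be the set of tuples assigned to $\sigma$. There are $Q\ge\beta2^{|B_s|-1}$ labels. Both $2/\beta$ and $s^M$ are $Q^{o(1)}$, so the loss is $o(1)$. All these objects can be found by listing the colorings and the paths, in time $\exp(s^C)$. □

**5. Why the whole reconstruction works.**

PROOF OF THEOREM 2. Run Algorithm 9, and grow a piece from each output by Algorithm 11. With probability $1-O(1/N)$, both $E_{\rm unique}$ and the conclusion of Proposition 10 hold. Every busy site is then the center of an output. Statements (a) and (b) follow from $(*)$, since $2dH\le L^2$. □

PROOF OF COROLLARY 3. The rescaled walk and its local times converge jointly, in the uniform topology, to Brownian motion and its local times [21]. Brownian local time is continuous and strictly positive in the interior of the range [20]. So for each $\beta>0$, with probability tending to one, every site of the range at distance at least $\beta\sqrt N$ from both ends is busy for $\delta=\frac14$.

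Return the longest piece given by Theorem 2. By (b), its length is at least $1-o(1)$ times that of the range. By (a), it lies within distance $L^2$ of the range. □

PROOF OF THEOREM 1. Let $d=1$. We may assume $N\le n^3$. Lift the walk to $\mathbb Z$. By the preceding argument and $\sqrt N/n\to\infty$, the lifted walk has an interval of at least $n$ busy sites with probability tending to one. Then the whole cycle is busy, and Theorem 2 applies with $\delta=\frac14$.

Let $d\ge2$. We may assume $\delta\le1$ and $N=\lceil n^{d+\delta}\rceil$. Expected hitting times on the torus are at most $Cn^d\log n$ [10, Chapter 10]. So in each block of $\lceil2Cn^d\log n\rceil$ steps, a given site is hit with conditional probability at least $\frac12$. With probability tending to one, every site therefore receives at least $n^{\delta/2}$ counted visits. Apply Theorem 2 with the exponent $\delta'=\delta/(3(d+\delta))$, and return a piece that covers the torus. □

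PROOF OF COROLLARY 4. Let $N$ be the total number of observations, and use the exponent $\delta'$ above. We repeat the hitting estimate of Section 4.3, now with $\sum_{j\le r^2}p_j(0)\le C\log r$. Each walk hits a given site of $B_r$ by time $r^2/2$ with probability at least $cr^{2-d}/\log r$. So all of $B_r$ is busy with probability tending to one.

To select the right piece, run Algorithm 9 also on the records cut off after $\lfloor r/2\rfloor$ steps, with the same $N$. The origin is busy for these records too, so with probability tending to one we obtain a picture, and its center lies in $B_r$. This picture is also an output for the full records. By $(*)$, the piece grown from it covers $B_r$. □

PROOF OF COROLLARY 5. There is $\beta>0$ such that, a.s., generation $i$ has between $e^{\beta i}$ and $2^i$ particles for all large $i$. From each of them follow one line of descent, chosen without regard to colors, for $i^{15}$ steps. Given the tree and the positions in generation $i$, these are independent simple random walks starting in $B_i$. Apply our algorithms with $N=4^i$ and a small $\delta$ depending on $\beta$, and call this *level* $i$.

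By (1), each walk hits a given site of $B_{i^3}$ within $i^6+1$ steps with probability at least $i^{-C}$. By the Borel–Cantelli lemma, the following holds a.s. for all large $i$: the conclusions of Proposition 10 and $(*)$ hold at level $i$, all sites of $B_{i^3}$ are busy, and all pieces come from $B_{2i^{15}}$.

Use the levels $i_1=2$ and $i_{j+1}=i_j^6$. By (7) and the Borel–Cantelli lemma, a.s. for all large $j$, each piece of level $i_{j-1}$ fits into the scenery on $B_{2i_j^{15}}$ by exactly one isometry. Its true position lies in $B_{2i_j^{5/2}}$.

Let $\Pi_j$ be a piece of level $i_j$ that contains a copy of a piece of level $i_{j-1}$. Such a piece exists for large $j$. One of its windows meets $B_{2i_j^{5/2}}$, and so is centered in $B_{i_j^3}$. By $(*)$, $\Pi_j$ covers $B_{i_j^3}$. Consequently, for all large $j$, $\Pi_j$ fits into $\Pi_{j+1}$ in exactly one way.

As in [14, Section 3], start at the first index from which these fits are unique, and place each piece over its predecessor. The limit is a copy of $\xi$ on all of $\mathbb Z^d$. By Fubini's theorem, the random choices of the algorithm can be fixed once and for all. The reconstruction is then a measurable function of the marked tree. □

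## REFERENCES

[1] Benjamini, I. and Kesten, H. (1996). Distinguishing sceneries by observing the scenery along a random walk path. *J. Anal. Math.* **69** 97–135.

[2] Borwein, P., Erdélyi, T. and Kós, G. (1999). Littlewood-type problems on $[0,1]$. *Proc. London Math. Soc.* **79** 22–46.

[3] De, A., O'Donnell, R. and Servedio, R. (2017). Optimal mean-based algorithms for trace reconstruction. In *Proc. 49th ACM Symposium on Theory of Computing*.

[4] den Hollander, F. and Steif, J. E. (2006). Random walk in random scenery: A survey of some recent results. *IMS Lecture Notes Monogr. Ser.* **48** 53–65.

[5] Holden, N., Pemantle, R., Peres, Y. and Zhai, A. (2019). Subpolynomial trace reconstruction for random strings and arbitrary deletion probability. *Math. Stat. Learn.* **2** 275–309.

[6] Holenstein, T., Mitzenmacher, M., Panigrahy, R. and Wieder, U. (2008). Trace reconstruction with constant deletion probability and related results. In *Proc. 19th ACM–SIAM Symposium on Discrete Algorithms*.

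[7] Kesten, H. (1998). Distinguishing and reconstructing sceneries from observations along random walk paths. In *Microsurveys in Discrete Probability* 75–83. Amer. Math. Soc.

[8] Lawler, G. F. and Limic, V. (2010). *Random Walk: A Modern Introduction.* Cambridge Univ. Press.

[9] Lember, J. and Matzinger, H. (2008). Information recovery from a randomly mixed up message-text. *Electron. J. Probab.* **13** 396–466.

[10] Levin, D. A. and Peres, Y. (2017). *Markov Chains and Mixing Times*, 2nd ed. Amer. Math. Soc.

[11] Lindenstrauss, E. (1999). Indistinguishable sceneries. *Random Structures Algorithms* **14** 71–86.

[12] Löwe, M. and Matzinger, H. (2002). Scenery reconstruction in two dimensions with many colors. *Ann. Appl. Probab.* **12** 1322–1347.

[13] Löwe, M., Matzinger, H. and Merkl, F. (2004). Reconstructing a multicolor random scenery seen along a random walk path with bounded jumps. *Electron. J. Probab.* **9** 436–507.

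[14] Matzinger, H. (2005). Reconstructing a two-color scenery by observing it along a simple random walk path. *Ann. Appl. Probab.* **15** 778–819.

[15] Matzinger, H. and Pachon, A. (2011). DNA approach to scenery reconstruction. *Stochastic Process. Appl.* **121** 2455–2473.

[16] Matzinger, H., Pachon, A. and Popov, S. (2017). Reconstruction of a multidimensional scenery with a branching random walk. *Ann. Appl. Probab.* **27**. arXiv:1511.00973.

[17] Matzinger, H. and Rolles, S. W. W. (2003). Reconstructing a piece of scenery with polynomially many observations. *Stochastic Process. Appl.* **107** 289–300.

[18] Matzinger, H. and Rolles, S. W. W. (2006). Retrieving random media. *Probab. Theory Related Fields* **136** 469–507.

[19] Nazarov, F. and Peres, Y. (2017). Trace reconstruction with $\exp(O(n^{1/3}))$ samples. In *Proc. 49th ACM Symposium on Theory of Computing*.

[20] Ray, D. (1963). Sojourn times of diffusion processes. *Illinois J. Math.* **7** 615–630.

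[21] Révész, P. (2013). *Random Walk in Random and Non-Random Environments*, 3rd ed. World Scientific.

[22] Schwartz, J. T. (1980). Fast probabilistic algorithms for verification of polynomial identities. *J. ACM* **27** 701–717.
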